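\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\F}{\mathbb F}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}

\title{Lasserre Integrality Gaps for Undirected Disjoint Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The node-disjoint and edge-disjoint paths problems in undirected graphs are only known to admit polynomial approximation ratios, but their known hardness is subpolynomial. The standard flow LP has a polynomial integrality gap for a very simple reason, which leaves room for a stronger relaxation to do much better. We show that the Lasserre hierarchy does not: its integrality gap is at least $n^{1/28-\eps}$ after $n^{\Omega(\eps)}$ levels, even for node-disjoint paths in square grids and edge-disjoint paths in walls. The same construction shows that both problems are hard to approximate within a polynomial factor if the Projection Games Conjecture holds, or if \textsc{Densest $k$-Subgraph} is hard to approximate within a polynomial factor.
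\end{abstract}

\section{Introduction}
In \textsc{Node-Disjoint Paths} (NDP) we are given an undirected $n$-vertex graph and a list of pairs of vertices $(s_i,t_i)$, and must connect as many pairs as possible by node-disjoint paths. In \textsc{Edge-Disjoint Paths} (EDP) the paths only need to be edge-disjoint. These are two of the most basic routing problems. They arise in VLSI layout and network design, and they are central to graph minor theory, which solves them for a constant number of pairs~\cite{RS95}.

For an unbounded number of pairs, both problems have $O(\sqrt n)$-approximations~\cite{KS04,CKS06}. Strong assumptions on the graph have so far only improved the exponent. There is an $\tilde O(n^{9/19})$-approximation for NDP in planar graphs~\cite{CKL16}, and an $\tilde O(n^{1/4})$-approximation for NDP in grids and EDP in walls~\cite{CK15}. In contrast, a polylogarithmic ratio is possible if every edge may be used twice~\cite{CL16}.

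The standard relaxation for both problems is the multicommodity flow LP, which has integrality gap $\Omega(\sqrt n)$~\cite{GVY97}. But in that example every two pairs are in conflict, and conflicts of this kind are just what semidefinite programs are good at detecting. So is there a stronger relaxation with a subpolynomial gap? Is a subpolynomial approximation possible at all? Chuzhoy and Li~\cite{CL16} point out the second question for walls.

Hardness results have come close to an answer. After a polylogarithmic lower bound~\cite{ACGKTZ10}, Chuzhoy, Kim, and Nimavat proved hardness of $2^{\Omega(\sqrt{\log n})}$~\cite{CKN17}. They later showed that NDP in grids and EDP in walls are hard to approximate within $2^{\log^{1-\eps}n}$ unless NP has randomized quasi-polynomial time algorithms, and within $n^{\Omega(1/(\log\log n)^2)}$ under a stronger assumption~\cite{CKN18}. All of these bounds are $n^{o(1)}$. They allow, for example, that for every $\eps>0$ a constant number of levels of the Lasserre hierarchy gives an $n^\eps$-approximation.

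\subsection{Our Results and Techniques}
We rule this out unconditionally, even for a polynomial number of levels. The relaxations below are the Lasserre lifts of the polynomial-size flow LP.

\begin{theorem}\label{thm:ndp}
Let $0<\eps<1$ be a constant. In every sufficiently large $n$-vertex square grid there is an instance of NDP on which the $n^{\Omega(\eps)}$-th level Lasserre SDP has integrality gap at least $n^{1/28-\eps}$.
\end{theorem}

\begin{theorem}\label{thm:edp}
The same bound holds for EDP in walls, and hence in planar graphs of maximum degree three.
\end{theorem}

To the best of our knowledge, no polynomial gap was previously known to survive even every constant number of levels. The bounds carry over to the weaker Sherali--Adams and Lov\'asz--Schrijver hierarchies~\cite{Lau03}.

Our approach comes from the integrality gaps of Dinitz, Nazari, and Zhang for spanners~\cite{DNZ19}, which build on~\cite{Tul09,CMMV17}. They take a constraint satisfaction problem (CSP) whose Lasserre solution satisfies every constraint, and associate each edge of a network with a small partial assignment. They then write each slack moment matrix of the network as a nonnegative combination of moment matrices of the CSP. Three difficulties arise when we try this for disjoint paths.

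First, a routing is a global object. We use the layout of~\cite{CKN18}, in which each label of each variable is a block of terminals and a thick bundle of paths winds past the blocks. The position of one path in such a bundle normally depends on which other pairs are routed. We avoid this by reserving a lane for every constraint, whether or not it is used. What happens at a vertex can then be computed by four adaptive queries to the assignment. The leaves of this decision tree give the decomposition of the slack moment matrices.

Second, the layout needs many nearly disjoint solutions of the CSP at once. We get them from a tensor power of a single Lasserre solution.

Third, it is not enough that the CSP has no good assignment. The crossing number argument of~\cite{CKN18} only turns a large routing into a small dense subgraph of the label-extended graph, and this subgraph may use many labels of each variable. We therefore build a CSP from random linear equations and bound the density of all the subgraphs that can arise.

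\paragraph{Extensions.}
The same layout gives reductions that lose only a constant factor in the exponent. The proof of the following theorem is in Appendix~\ref{app:hard}.

\begin{theorem}\label{thm:hard}
Suppose that for some constant $0<\delta<1$, NDP in grids or EDP in walls has a polynomial-time $n^\delta$-approximation. Then, with absolute constants in the $O(\cdot)$ notation, there is
\begin{enumerate}
\item[(a)] a polynomial-time algorithm that satisfies an $N^{-O(\delta^{1/4})}$ fraction of the constraints of any satisfiable bipartite 2-CSP with $N$ variable--label pairs, and
\item[(b)] a randomized polynomial-time $N^{O(\sqrt\delta)}$-approximation for \textsc{Densest $k$-Subgraph} in $N$-vertex graphs.
\end{enumerate}
\end{theorem}

The Projection Games Conjecture~\cite{Mos15} implies that, for some $c>0$, it is NP-hard to distinguish satisfiable bipartite 2-CSPs from those of value at most $N^{-c}$. Taking $\delta$ small enough in part (a) gives the following.

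\begin{corollary}
If the Projection Games Conjecture holds and $\mathrm P\ne\mathrm{NP}$, then there is a constant $\delta>0$ such that neither NDP in grids nor EDP in walls has a polynomial-time $n^\delta$-approximation.
\end{corollary}

The reduction of~\cite{CKN18} does not give this, because it uses a special game whose solutions partition the labels. Part (b) gives the same conclusion under the Dense versus Random conjecture~\cite{BCCFV10}. A reduction from \textsc{Densest $k$-Subgraph} also follows from~\cite{CDGT23,CKN18}, but it has size $N^{O(\log N)}$ and so does not preserve polynomial ratios. We do not prove polynomial hardness from $\mathrm P\ne\mathrm{NP}$ alone, and we do not claim that the exponent $1/28$ is tight.

\section{Preliminaries: Lasserre Hierarchy}
We use the moment matrix form of the hierarchy~\cite{Las01,Lau03}. Logarithms are base two.

\begin{definition}
Let $K=\{z:Az\ge b\}$ be a polytope in the unit cube. Its $r$-th Lasserre lift consists of the vectors $(y_I)_{|I|\le 2r+2}$ with entries in $[0,1]$ and $y_\varnothing=1$ for which the moment matrix and, for every row $\ell$ of $A$, the slack moment matrix
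\[
(y_{I\cup J})_{|I|,|J|\le r+1},\qquad
\Big(\sum_i A_{\ell i}\,y_{I\cup J\cup\{i\}}-b_\ell\, y_{I\cup J}\Big)_{|I|,|J|\le r}
\]
are positive semidefinite (PSD). The objective is evaluated at $z_i=y_{\{i\}}$.
\end{definition}

For CSPs it is more convenient to work with linear functionals. Given variables $V$ and labels $\Sigma$, let $\mathcal J_t$ be the span of the real functions on $\Sigma^V$ that depend on at most $t$ variables.

\begin{definition}
A \emph{pseudo-expectation of order $t$} is a linear map $\pE:\mathcal J_{2t}\to\mathbb R$ with $\pE[1]=1$ and $\pE[p^2]\ge0$ for all $p\in\mathcal J_t$.
\end{definition}

Indicator functions are squares, so on any fixed set of at most $t$ variables $\pE$ is the expectation of a true distribution. We call this the \emph{local distribution}. We need two standard properties, which are proved in Appendix~\ref{app:lasserre}. The first is the transfer argument of~\cite{Tul09,DNZ19}, stated for decision trees in which each query returns the label of one variable.

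\begin{lemma}\label{lem:transfer}
Let $z$ map $\Sigma^V$ to the $0/1$ points of $K$. Suppose that every coordinate $z_i$ and every slack $(Az-b)_\ell$ is computed by a decision tree of depth $c$. If $\pE$ has order $t\ge 2c(r+1)$, then $y_I=\pE[\prod_{i\in I}z_i]$ lies in the $r$-th Lasserre lift of $K$.
\end{lemma}

\begin{lemma}\label{lem:tensor}
If $\pE$ has order $t$ on $\Sigma^V$, then for every $R$ there is a pseudo-expectation $\pE^{\otimes R}$ of order $t$ on $(\Sigma^R)^V$ whose local distributions consist of $R$ independent samples from those of $\pE$.
\end{lemma}

\section{2-CSPs: Background and the Starting Instance}\label{sec:csp}
\begin{definition}
A \emph{2-CSP} consists of a simple graph $(V,E)$, a label set $\Sigma$, and for each $e=uv\in E$ a set of label pairs that satisfy $e$. We call the elements of $V$ variables and those of $E$ constraints. The \emph{label-extended graph} has vertex set $V\times\Sigma$, and has an edge of \emph{color} $e$ between $(u,a)$ and $(v,b)$ whenever $(a,b)$ satisfies $e=uv$.
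\end{definition}

We identify a subgraph $F$ with its edge set, and write $V(F)$ for the set of endpoints of its edges. Its \emph{density} is $|F|/|V(F)|$. A subgraph of an edge-colored graph is \emph{proper} if each of its color classes is a matching. This corresponds to the ``bundle'' constraints of~\cite{CKN18}.

Our starting instance has parameters just below the log-density threshold for 2-CSPs identified in~\cite{CMMV17}. We construct it in Appendix~\ref{app:csp}.

\begin{lemma}\label{lem:csp}
For every constant $0<\eps<1$ and every sufficiently large prime $Q$, there is a 2-CSP with $|V|=|\Sigma|=Q^2$ and the following properties.
\begin{enumerate}
\item $Q^{3-\eps}/4\le|E|\le Q^{3-\eps}$.
\item There is a pseudo-expectation of order $t=Q^{\Omega(\eps)}$ whose local distributions satisfy every constraint with probability $1$. For at least half of the constraints, each of the two variables has a uniformly distributed label.
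\item Every proper subgraph of the label-extended graph with $p$ vertices has at most $9p^2/Q^2+21p\sqrt Q\log Q$ edges.
\end{enumerate}
\end{lemma}

\section{Lasserre Integrality Gap for \textsc{Node-Disjoint Paths}}\label{sec:ndp}
We first state the LP and define the instance. We then give a large fractional solution and show that all integral solutions are small.

\subsection{The Flow LP and its Lasserre Lifts}
Replace each edge by two opposite arcs. The variable $x_i$ indicates that pair $i$ is routed, and $f_{i,a}$ indicates that its path uses arc $a$. As usual, different pairs may share a terminal.
\[
\begin{array}{rll}
\text{LP}_{NDP}:\ \max&\sum_i x_i\\[2pt]
\text{s.t.}&f_i(\delta^+(v))-f_i(\delta^-(v))=x_i(\mathbf 1_{v=s_i}-\mathbf 1_{v=t_i})&\forall i,v\\[2pt]
&\sum_i\big(f_i(\delta^-(v))+x_i\mathbf 1_{v=s_i}\big)\le1&\forall v\\[2pt]
&0\le x_i,\,f_{i,a}\le1&\forall i,a
\end{array}
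\]
Let $\text{SDP}^r_{NDP}$ be the $r$-th Lasserre lift of this LP, with each equation written as two inequalities.

\subsection{Routing Instance}\label{sec:instance}
The instance is a simplified version of the layout in~\cite{CKN18}. We describe it in general, since we use it again in Appendix~\ref{app:hard}. Let $\Lambda$ be a simple graph on vertex set $[N]$ whose edges have colors in $[h]$. Let $R$ be a positive integer, and let $M=Rh$.

The \emph{strip} is the grid with $2M$ rows and $(N-1)(M+1)+1$ columns. For $w\in[N]$ and $\ell\in[h]$, let $z_{w,\ell}$ be the vertex in row $M+\ell$ and column $(w-1)(M+1)+1$. The vertical path $z_{w,1},\dots,z_{w,h}$ is \emph{block} $w$. There are $M$ columns strictly between consecutive blocks. For every edge $ww'$ of $\Lambda$ with color $\ell$ and $w<w'$, we create the pair $(z_{w,\ell},z_{w',\ell})$.

A \emph{host} is a planar graph $G$ of maximum degree at most four that contains the strip as a minor, such that the branch set of each $z_{w,\ell}$ has at most two vertices. We move the instance to $G$ by placing each terminal at a fixed vertex of its branch set. In $G$, block $w$ means the union of the branch sets of $z_{w,1},\dots,z_{w,h}$. So the blocks are disjoint connected sets with at most $2h$ vertices each. The next claim follows by folding the strip, as shown in Appendix~\ref{app:host}.

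\begin{claim}\label{claim:host}
There is a constant $C_0$ such that every square grid and every wall with at least $C_0NM^2$ vertices is a host.
\end{claim}

For the integrality gap, $\Lambda$ is the label-extended graph from Lemma~\ref{lem:csp}, and
\begin{equation}\label{eq:params}
N=Q^4,\qquad h=|E|,\qquad R=\lceil Q^2/4\rceil,\qquad\text{so that } NM^2\le Q^{14}.
\end{equation}

\subsection{Fractional Solution}
We first describe a family of integral routings. A \emph{schedule} consists of an \emph{owner} $o(w)\in[R]$ for every $w\in[N]$ and a subgraph $F$ of $\Lambda$, subject to two conditions. The two ends of each edge of $F$ must have the same owner, and no two edges of $F$ may have both the same owner and the same color.

\begin{lemma}\label{lem:route}
For every schedule $(o,F)$, the pairs of $F$ can be routed on node-disjoint paths in any host.
\end{lemma}
\begin{proof}
We draw $M$ left-to-right paths in the strip, called \emph{lanes}. Lane $(j,\ell)\in[R]\times[h]$ has number $\mu=(j-1)h+\ell$. Let $\sigma_w=M-(o(w)-1)h$. Lane $\mu$ crosses the column of block $w$ in row $\sigma_w+\mu\in[2M]$. In particular, lane $(o(w),\ell)$ contains $z_{w,\ell}$.

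Number the columns between blocks $w$ and $w+1$ from $1$ to $M$. Lane $\mu$ moves vertically from row $\sigma_w+\mu$ to row $\sigma_{w+1}+\mu$ in one of these columns, and is otherwise horizontal. It uses column $\mu$ if $\sigma_{w+1}\le\sigma_w$, and column $M+1-\mu$ otherwise. Of any two lanes, the one that is ahead in the direction of the vertical movement turns first. So in every column all rows used by lane $\mu$ are smaller than all rows used by lane $\mu+1$, and the lanes are node-disjoint.

We route an edge $ww'\in F$ with owner $j$ and color $\ell$ along lane $(j,\ell)$ from $z_{w,\ell}$ to $z_{w',\ell}$. Different edges use different lanes. Finally, fix a spanning tree in each branch set and a host edge for each strip edge. These lift the paths to node-disjoint paths in the host.
\end{proof}

Now take the parameters~\eqref{eq:params}, so that the colors are the constraints. Let $\xi\in(\Sigma^R)^V$, and view it as $R$ assignments $\xi^1,\dots,\xi^R$. Let the owner of $(v,a)$ be the least $j$ with $\xi^j_v=a$, or $1$ if there is no such $j$. For $e=uv$, call lane $(j,e)$ \emph{active} if $(\xi^j_u,\xi^j_v)$ satisfies $e$ and $j$ owns both $(u,\xi^j_u)$ and $(v,\xi^j_v)$. For each active lane, put the edge between these two vertices into $F$. This gives a schedule for every $\xi$.

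Let $z(\xi)$ be the $0/1$ solution of $\text{LP}_{NDP}$ given by the routing in the proof of Lemma~\ref{lem:route}. With $\pE$ from Lemma~\ref{lem:csp}, our fractional solution is
\[
y_I=\pE^{\otimes R}\Big[\prod_{i\in I}z_i(\xi)\Big].
\]

\begin{lemma}\label{lem:value}
The objective value of $y$ is $\Omega(Q^{5-\eps})$.
\end{lemma}
\begin{proof}
The objective value of $z(\xi)$ is the number of active lanes. Whether $(j,uv)$ is active depends only on $\xi_u$ and $\xi_v$, so we can compute with local distributions. Suppose that $u$ and $v$ both have uniform labels. The assignment $\xi^j$ satisfies $uv$ with probability $1$. Each of the other $R-1$ assignments is independent of it, and so agrees with it at $u$ or at $v$ with probability at most $2/Q^2$. Hence the lane is active with probability at least $1-2(R-1)/Q^2\ge1/2$. This applies to at least $Rh/2$ lanes.
\end{proof}

\subsubsection{Feasibility}
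The \emph{state} of a vertex in a node-disjoint routing consists of the pair whose path contains it, if there is one, and the arcs of that path at the vertex.

\begin{claim}\label{claim:local}
The state of each host vertex in $z(\xi)$ is computed by a decision tree of depth four, in which a query returns $\xi_v\in\Sigma^R$ for one variable $v$.
\end{claim}
\begin{proof}
The state of a host vertex is determined by the state of the strip vertex whose branch set contains it, and vertices outside the branch sets are never used. So consider a strip vertex that lies in the column of block $w$ or strictly between blocks $w$ and $w+1$. The owner of a block $(v,a)$ depends only on $\xi_v$. Thus at most two queries reveal the offsets $\sigma_w,\sigma_{w+1}$ that we need. These determine the lane $(j,e)$ through the vertex, if there is one, and its edges there.

We next query the two variables of $e$. They determine whether the lane is active, which pair it carries, and where the path of that pair begins and ends. This determines the state.
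\end{proof}

\begin{theorem}\label{thm:feasible}
The vector $y$ is feasible for $\text{SDP}^r_{NDP}$ with $r=\lfloor t/8\rfloor-1$.
\end{theorem}
\begin{proof}
The variable $x_i$ is determined by the state of $s_i$, and $f_{i,a}$ by the state of an end of $a$. The same holds for the slacks of the bounds on these variables. The slack of the capacity constraint at $v$ is determined by the state of $v$. The slacks of the conservation constraints are identically zero. By Claim~\ref{claim:local}, we can apply Lemma~\ref{lem:transfer} to $\pE^{\otimes R}$ with $c=4$.
\end{proof}

\subsection{Integral Solutions}
To handle EDP later, we consider slightly more general routings. A routing is \emph{clean} if its paths are edge-disjoint, no vertex is an endpoint of two paths, and no vertex is interior to two paths. Node-disjoint routings are clean.

\begin{lemma}\label{lem:sound}
With the parameters~\eqref{eq:params}, every clean routing in a host has $O(Q^{9/2}\log^2Q)$ paths.
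\end{lemma}

The main step is to break the routed pairs into small pieces, following~\cite{CKN18}. We use two known results. Every simple graph $F$ has a cut with at least a third of the vertices on each side and $O\big(\sqrt{\operatorname{cr}(F)+\sum_w\deg(w)^2}\big)$ edges, where $\operatorname{cr}$ is the crossing number~\cite{PSS96}. Also, a cut with at least a quarter of the vertices on each side, and size $O(\log|V(F)|)$ times that of the best cut of the first kind, can be found in deterministic polynomial time~\cite{LR99}.

\begin{claim}\label{claim:pieces}
Let $\Lambda$ and $R$ be arbitrary. Given a clean routing of $m$ pairs in a host, we can find in polynomial time a proper subgraph of $\Lambda$ with at least $m/2$ edges in which every component has at most $H=C_1h\log^4N$ edges. Here $C_1$ is an absolute constant.
\end{claim}
\begin{proof}
The routed pairs form a proper subgraph, since two edges of the same color at a vertex $w$ would share a terminal. Let $F$ be any subset of these edges, and discard the other paths. We show that $\operatorname{cr}(F)\le8h|F|$.

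Fix a planar embedding of the host. For each $w\in V(F)$, let $D_w$ be a thin closed disc around a spanning tree of block $w$, chosen so that the discs are disjoint. Host edges cross the boundary of $D_w$ in at most $8h$ points, and each of these points lies on at most one path. The paths meet $D_w$ in two kinds of arcs. There are $\deg_F(w)$ arcs from an endpoint of a path to the boundary, and at most $4h$ arcs from the boundary to the boundary. Since the routing is clean, the arcs of the second kind are pairwise disjoint, and the paths are disjoint outside the discs.

Identify $D_w$ with a round disc, and draw $w$ at a generic interior point. Replace each arc of the second kind by the chord with the same ends. The original arcs were disjoint, so the chords do not cross. Replace each arc of the first kind by a segment from $w$ to its boundary point. This creates at most $4h\deg_F(w)$ crossings in $D_w$. After shortcutting self-crossings, we have a drawing of $F$ with at most $8h|F|$ crossings.

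Since $F$ is proper, $\sum_w\deg_F(w)^2\le2h|F|$. So we can find a cut of $F$ with $O(\sqrt{h|F|}\log N)$ edges and at most $3/4$ of the vertices on each side. Starting from all routed pairs, we delete such a cut from every piece that has more than $H$ edges, and recurse. Each level of the recursion deletes an $O(1/(\sqrt{C_1}\log N))$ fraction of the edges, and there are $O(\log N)$ levels. If $C_1$ is large enough, half of the edges remain.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Let $F$ be a component from Claim~\ref{claim:pieces}, with $p$ vertices. By Lemma~\ref{lem:csp}(3), either $|F|\le42p\sqrt Q\log Q$ or $|F|\le18p^2/Q^2$. In the second case we also use $|F|\le H=O(Q^3\log^4Q)$, and the geometric mean of the two bounds gives $|F|\le p\sqrt{18H}/Q$. So $|F|=O(p\sqrt Q\log^2Q)$ in both cases. The components have at most $N=Q^4$ vertices in total, and they contain half of the routed pairs.
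\end{proof}

\subsection{Proof of Theorem~\ref{thm:ndp}}\label{sec:final}
By Bertrand's postulate there is a prime $Q=\Theta(n^{1/14})$ with $C_0Q^{14}\le n$. By Claim~\ref{claim:host} and~\eqref{eq:params}, the grid is a host. By Theorem~\ref{thm:feasible} and Lemma~\ref{lem:value}, the SDP has value $\Omega(Q^{5-\eps})$ at level $n^{\Omega(\eps)}$. By Lemma~\ref{lem:sound}, the integrality gap is $\Omega(Q^{1/2-\eps}/\log^2Q)$, which is at least $n^{1/28-\eps}$ for large $n$. \qed

\section{Lasserre Integrality Gap for \textsc{Edge-Disjoint Paths}}\label{sec:edp}
A \emph{wall} is obtained from a square grid by deleting the edge between rows $i$ and $i+1$ in column $j$ whenever $i+j$ is odd, and then deleting the vertices of degree one. The LP for EDP replaces the vertex capacities in $\text{LP}_{NDP}$ by $\sum_i(f_{i,(u,v)}+f_{i,(v,u)})\le1$ for every edge $uv$. We use the same instance as before, with a wall as the host.

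Each routing $z(\xi)$ is edge-disjoint, and the slack of the capacity constraint for $uv$ is determined by the state of $u$. So Theorem~\ref{thm:feasible} and Lemma~\ref{lem:value} still hold.

Now consider any edge-disjoint routing. A wall has maximum degree three, so no vertex is interior to two paths, and each path shares an endpoint with at most four others. A greedy selection therefore gives a clean routing with at least a fifth of the paths, and Lemma~\ref{lem:sound} applies to it. Theorem~\ref{thm:edp} now follows from the calculation in Section~\ref{sec:final}. \qed

\appendix
\section{Proofs about the Lasserre Hierarchy}\label{app:lasserre}
\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
A function computed by a tree of depth $c$ is a linear combination of the indicators of its leaves, so it lies in $\mathcal J_c$. Hence $z_I=\prod_{i\in I}z_i$ lies in $\mathcal J_{c|I|}\subseteq\mathcal J_t$ when $|I|\le2r+2$. Both $z_I$ and $1-z_I$ equal their own squares, so $y_I\in[0,1]$. Since $z_Iz_J=z_{I\cup J}$, the quadratic form of the moment matrix at a vector $u$ is $\pE[p^2]\ge0$, where $p=\sum_Iu_Iz_I$.

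Write a slack as $\sum_\pi g_\pi\mathbf 1_\pi$, where $\pi$ ranges over the reachable leaves of its tree. Each $g_\pi$ is nonnegative, since $z$ always lies in $K$. The quadratic form of the slack moment matrix is
\[
\pE\Big[\sum_\pi g_\pi\mathbf 1_\pi\,p^2\Big]=\sum_\pi g_\pi\,\pE\big[(\mathbf 1_\pi p)^2\big]\ge0,
\]
because now $p\in\mathcal J_{cr}$ and so $\mathbf 1_\pi p\in\mathcal J_t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tensor}]
A function on $(\Sigma^R)^V$ that depends on $s$ variables is a linear combination of products $\prod_jp_j(\xi^j)$ with $p_j\in\mathcal J_s$, so it lies in $\mathcal J_s^{\otimes R}$. Define $\pE^{\otimes R}$ on $\mathcal J_{2t}^{\otimes R}$ by sending such a product to $\prod_j\pE[p_j]$. This has the stated local distributions. The form $(p,p')\mapsto\pE^{\otimes R}[pp']$ on $\mathcal J_t^{\otimes R}$ is a tensor power of a PSD form, and so is PSD.
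\end{proof}

\section{Proofs from Section~\ref{sec:csp}}\label{app:csp}
Let $\F=\F_Q$, $|V|=Q^2$, and $\Sigma=\F^2$. Each pair $e=uv$ of distinct variables becomes a constraint with probability $Q^{-1-\eps}$. The constraint on the labels $x_u,x_v$ is
\[
\langle\alpha_{e,u},x_u\rangle+\langle\alpha_{e,v},x_v\rangle=\beta_e,
\]
where $\alpha_{e,u},\alpha_{e,v}$ are uniform in $\F^2\setminus\{0\}$ and $\beta_e$ is uniform in $\F$. All choices are independent. We show that each part of Lemma~\ref{lem:csp} holds with probability $1-o(1)$. By a Chernoff bound, all degrees lie between $Q^{1-\eps}/2$ and $2Q^{1-\eps}$, which gives part 1.

\subsection{The Pseudo-Expectation}
For $\lambda\in\F^E$, let $|\lambda|$ be the size of its support, and define $\alpha(\lambda)\in(\F^2)^V$ by $\alpha(\lambda)_v=\sum_{e\ni v}\lambda_e\alpha_{e,v}$. For $\gamma\in(\F^2)^V$, let $\wt(\gamma)$ be the number of $v$ with $\gamma_v\ne0$. Let $L=Q^{\eps/5}$. Call a variable $v$ \emph{bad} if there is a $\lambda$ with $|\lambda|\le L$ such that $\alpha(\lambda)$ is nonzero exactly at $v$.

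\begin{claim}\label{claim:expand}
With probability $1-o(1)$, we have $\wt(\alpha(\lambda))>\eps|\lambda|/4$ whenever $1\le|\lambda|\le L$, and there are $o(Q^2)$ bad variables.
\end{claim}
\begin{proof}
We bound the expected number of $\lambda$ with $|\lambda|=m$ and $\wt(\alpha(\lambda))\le w$. Suppose that the support of $\lambda$ touches $s\le2m$ variables. There are at most $Q^{2s}s^{2m}$ such supports. Each is present with probability $Q^{-(1+\eps)m}$ and carries at most $Q^m$ vectors $\lambda$.

At each touched variable, $\alpha(\lambda)_v=0$ has probability at most $1/(Q^2-1)\le2/Q^2$, and these events are independent. So the probability that at least $s-w$ of them occur is at most $4^sQ^{2w-2s}$. The expected number is therefore at most
\[
\sum_{s\le2m}4^ss^{2m}Q^{2w-\eps m}\le Q^{2w}\big(128m^2Q^{-\eps}\big)^m.
\]
For $w=\lfloor\eps m/4\rfloor$ and $m\le L$ this is at most $(128Q^{-\eps/10})^m$, which sums to $o(1)$ over $m\ge1$. For $w=1$ the sum over $1\le m\le L$ is $O(Q^{2-3\eps/5})$. Markov's inequality gives both statements.
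\end{proof}

We now use the construction of Grigoriev and Schoenebeck~\cite{Gri01,Sch08,Tul09}. Let $t=\lfloor\eps L/24\rfloor$, let $\omega=e^{2\pi i/Q}$, and let $\chi_\gamma(x)=\omega^{\langle\gamma,x\rangle}$. The characters with $\wt(\gamma)\le s$ form a basis of the complexification of $\mathcal J_s$.

Call $\gamma$ \emph{derivable} if $\gamma=\alpha(\lambda)$ for some $\lambda$ with $|\lambda|\le L/3$. By Claim~\ref{claim:expand}, this $\lambda$ is unique. For $\wt(\gamma)\le2t$, set $\pE[\chi_\gamma]=\omega^{\langle\lambda,\beta\rangle}$ if $\gamma$ is derivable, and $\pE[\chi_\gamma]=0$ otherwise. Then $\pE[1]=1$. Negating $\gamma$ conjugates the value, so $\pE$ is real on real functions.

Suppose that $|\lambda|,|\lambda'|\le L/3$ and $\wt(\alpha(\lambda-\lambda'))\le2t$. Then Claim~\ref{claim:expand} gives $|\lambda-\lambda'|\le8t/\eps\le L/3$. This has two consequences. First, ``$\gamma-\gamma'$ is derivable'' is an equivalence relation on the vectors of weight at most $t$. Second, if we fix $\gamma_0$ in a class and put $\psi(\gamma)=\pE[\chi_{\gamma-\gamma_0}]$, then $\pE[\chi_{\gamma-\gamma'}]=\psi(\gamma)\overline{\psi(\gamma')}$ within that class. So for real $p=\sum_\gamma p_\gamma\chi_\gamma\in\mathcal J_t$,
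\[
\pE[p^2]=\sum_{\text{classes }C}\Big|\sum_{\gamma\in C}p_\gamma\psi(\gamma)\Big|^2\ge0.
\]

The indicator that $e$ is satisfied is the average of $\omega^{-\langle\lambda,\beta\rangle}\chi_{\alpha(\lambda)}$ over the $Q$ vectors $\lambda$ that vanish outside $e$. So its pseudo-expectation is $1$. If $v$ is not bad, every nontrivial character of $x_v$ has pseudo-expectation $0$, so $x_v$ is uniform. The bad variables touch $o(Q^{3-\eps})=o(|E|)$ constraints. This proves part 2.

\subsection{Proper Subgraphs}
A set $P\subseteq V\times\Sigma$ \emph{hits} a constraint $e$ if it contains both ends of an edge of color $e$.

\begin{claim}\label{claim:hit}
With probability $1-o(1)$, every $S\subseteq V$ contains at most $3|S|^2/Q+5|S|\log Q$ constraints, and every $P\subseteq V\times\Sigma$ hits at most $3|P|^2/Q^2+5|P|\log Q$ constraints.
\end{claim}
\begin{proof}
For a fixed set, each count is a sum of independent indicators. The first has mean at most $|S|^2/(2Q)$. If $P$ contains $t_v$ labels of $v$, then the pair $uv$ is a constraint hit by $P$ with probability at most $Q^{-1}\cdot t_ut_v/Q$. So the second has mean at most $|P|^2/(2Q^2)$. Such a sum reaches $x$ with probability at most $2^{-x}$ whenever $x$ is at least six times its mean. Thus a set of size $s\ge1$ fails with probability at most $Q^{-5s}$, and there are at most $Q^{4s}$ sets of each kind.
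\end{proof}

Let $F$ be a proper subgraph with $p$ vertices and with $m_e$ edges of color $e$. Then
\[
|F|=\sum_e\min\{m_e,Q\}+\sum_{\tau>Q}|\{e:m_e\ge\tau\}|.
\]
To bound the first sum, put each vertex of $F$ into a set $P$ independently with probability $Q^{-1/2}$. The edges of color $e$ form a matching, so $P$ hits $e$ with probability at least $1-(1-1/Q)^{m_e}\ge\min\{m_e,Q\}/(2Q)$. We have $\mathbb E|P|=p/\sqrt Q$ and $\mathbb E|P|^2\le p^2/Q+p/\sqrt Q$. Taking expectations in Claim~\ref{claim:hit} shows that the first sum is at most $6p^2/Q^2+16p\sqrt Q\log Q$.

For the second sum, let $S_\tau$ be the set of variables with at least $\tau$ labels in $V(F)$. Since $F$ is proper, $m_e\ge\tau$ implies that both variables of $e$ lie in $S_\tau$. Also $\sum_\tau|S_\tau|=p$, and $|S_\tau|\le p/Q$ for $\tau>Q$. By Claim~\ref{claim:hit}, the second sum is at most $3p^2/Q^2+5p\log Q$. Adding the two bounds proves part 3. \qed

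\section{Proof of Claim~\ref{claim:host}}\label{app:host}
The strip has $a=2M$ rows and $W\le N(M+1)$ columns. Cut it into pieces of $b=\lceil\sqrt{aW}\rceil$ columns, padding the last piece. Stack the pieces vertically, with every second piece rotated by $180^\circ$. Corresponding rows of consecutive pieces can be joined by $a$ nested U-shaped paths, alternately on the right and on the left. This uses $b+2a$ columns and $a\lceil W/b\rceil$ rows, and both numbers are $O(M\sqrt N)$.

We obtain a subdivision of the strip in which only horizontal edges are subdivided. Every horizontal edge has an end outside the blocks, and we add its subdividing vertices to the branch set of that end. So every large enough square grid is a host in which the block vertices have singleton branch sets.

In the interior of a wall, contract the horizontal edge between columns $2j-1$ and $2j$, for every $j$ and in every row. Between two consecutive rows, exactly one of these two columns has a vertical edge. So the wall contains a square grid with a constant fraction of its size as a minor, with branch sets of size two. Composing the two minors proves the claim. \qed

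\section{Projection Games and \textsc{Densest $k$-Subgraph}}\label{app:hard}
In this appendix we assume the $n^\delta$-approximation of Theorem~\ref{thm:hard}. We also assume that $N$ is large in terms of $\delta$, since smaller inputs can be solved by brute force.

\subsection{Finding a Small Dense Subgraph}
The routing instance needs many disjoint solutions, but an arbitrary input may have only one. As in~\cite{CDGT23}, we overlay many copies of the input. We keep the size polynomial by arranging the copies with large girth, using the construction of Margulis~\cite{Mar82}.

\begin{lemma}\label{lem:oracle}
Let $\Lambda$ be a simple graph with at most $N$ vertices, which are divided into $k\le4N$ classes, and with $h\le N^2$ edge colors. Suppose that $\Lambda$ has a subgraph $F^*$ with $m\ge1$ edges of distinct colors and at most one vertex in each class. Then we can find in polynomial time a proper subgraph with at most $h\log^5N$ edges and density at least $m/(k\rho)$, where $\rho=N^{O(\sqrt\delta)}$.
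\end{lemma}
\begin{proof}
Let $\kappa=\lceil\delta^{-1/2}\rceil$, and number the vertices from $1$. It is classical that $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free group (see~\cite{Mar82}). So the matrices $s_w=A^wBA^{-w}$, for $w\in[N]$, freely generate a subgroup. They and their inverses have entries of absolute value at most $8N^2$. Choose a prime $q$ between $2(16N^2)^{4\kappa}$ and twice that number, and let $\Gamma=\mathrm{SL}_2(\F_q)$. Then no nonempty reduced word of length at most $4\kappa$ in the $s_w$ is the identity in $\Gamma$.

Let $\Lambda'$ have vertex set $[k]\times\Gamma$. For each $g\in\Gamma$ it contains a colored copy of $\Lambda$, in which a vertex $w$ of class $i$ is placed at $(i,gs_w)$. We claim the following.

\smallskip
\noindent$(*)$ For $2\le j\le2\kappa$, there is no cyclic sequence of copies $g_1,\dots,g_j$ with $g_i\ne g_{i+1}$, together with distinct vertices $v_1,\dots,v_j$, such that each $v_i$ lies in both copy $g_i$ and copy $g_{i+1}$.
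\smallskip

Indeed, $v_i$ would give an equation $g_is_{w_i}=g_{i+1}s_{w_i'}$. Here $w_i\ne w_i'$ because $g_i\ne g_{i+1}$, and $w_i'\ne w_{i+1}$ because $v_i\ne v_{i+1}$. So $\prod_is_{w_i}s_{w_i'}^{-1}$ would be a reduced word of length $2j$ equal to the identity. In particular, two copies share at most one vertex, and $\Lambda'$ is simple.

Build the instance of Section~\ref{sec:instance} from $\Lambda'$ with $R=|\Gamma|$. It has a host with $n=N^{O(\kappa)}$ vertices. If $w\in V(F^*)$ lies in class $i$, let $g$ own $(i,gs_w)$, and choose the remaining owners arbitrarily. The $R$ copies of $F^*$ then form a schedule, so by Lemma~\ref{lem:route} the optimum is at least $Rm$.

Run the approximation algorithm, pass to a clean routing as in Section~\ref{sec:edp}, and apply Claim~\ref{claim:pieces}. Since $\Lambda'$ has $kR$ vertices, some component $F$ has density at least $m/(10kn^\delta)$. It is proper and has at most $h\log^5N$ edges, so it has $p\le N^3$ vertices.

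Let $F_g$ be the part of $F$ in copy $g$, and consider only the nonempty parts. Put an arbitrary auxiliary tree on each set $V(F_g)$. The union of these trees has no cycle of length at most $2\kappa$, since splitting such a cycle into maximal runs from one tree would contradict $(*)$. By the Moore bound, the union has at most $2p^{1+1/\kappa}$ edges. Hence
\[
\sum_g|V(F_g)|\le2\sum_g(|V(F_g)|-1)\le4p^{1+1/\kappa}.
\]
So some $F_g$ has density at least $m/(40kn^\delta N^{3/\kappa})$, and it is a copy of a proper subgraph of $\Lambda$. We return the densest part over all components. Finally, $40n^\delta N^{3/\kappa}=N^{O(\sqrt\delta)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}(a)}
We first make the constraint graph nearly regular. Group the variables on each side by degree, up to factors of two. Some pair of groups $X,Y$ carries an $\Omega(1/\log^2N)$ fraction of the constraints, and we keep only those. The groups have degree bounds $d_X,d_Y$ with $|X|d_X,|Y|d_Y\le2|E|$. Replace each variable of $X$ by $d_X$ clones and each variable of $Y$ by $d_Y$ clones, and impose each constraint on all pairs of clones.

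The new instance is satisfiable and has size $N^{O(1)}$. From any of its assignments, choosing a random clone of each variable satisfies the same fraction of the kept constraints in expectation. This step, and the random choice below, can be derandomized by conditional expectations. So we may assume that all degrees are at most some $d$, and that $|E|=\Omega(d|V|/\log^2N)$.

The next claim uses the idea from~\cite{CKN18} of recursing on a smaller instance whenever the algorithm returns too many labels.

\begin{claim}\label{claim:partial}
Given $E_0\subseteq E$ with $|E_0|\ge|E|/2$, we can find a nonempty $S\subseteq V(E_0)$ and an assignment to $S$ that satisfies at least $d|S|/N^{O(\delta^{1/4})}$ constraints inside $S$.
\end{claim}
\begin{proof}
Let $T=\lceil N^{\delta^{1/4}}\rceil$. In step $i$ we have a nonempty set $E_i\subseteq E_0$ of density $D_i=|E_i|/|V(E_i)|$. Apply Lemma~\ref{lem:oracle} to its label-extended graph, with one class for each variable of $V(E_i)$. A satisfying assignment provides $F^*$. We obtain a proper subgraph $F$ with density at least $D_i/\rho$ and at most $|E_i|\log^5N$ edges. Let $m_e$ be its number of edges of color $e$, and let $E^\tau=\{e:m_e\ge\tau\}$. A variable of $V(E^\tau)$ has at least $\tau$ labels in $V(F)$, so $\sum_\tau|V(E^\tau)|\le|V(F)|$.

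Suppose that $\sum_{\tau>T}|E^\tau|\ge|F|/2$. Then some nonempty $E^\tau$ with $\tau>T$ has density at least $D_i/(2\rho)$, and we continue with $E_{i+1}=E^\tau$. Since $|E^\tau|\le|F|/T\le|E_i|/\sqrt T$ and $|E_0|\le N^2$, this happens at most $4\delta^{-1/4}$ times.

Otherwise, keep $\min\{m_e,T\}$ edges of each color. At least half of $F$ remains, so the density is at least
\[
D:=\frac{D_i}{2\rho}\ge\frac{D_0}{(2\rho)^{4\delta^{-1/4}+1}}\ge\frac{d}{N^{O(\delta^{1/4})}}.
\]
Repeatedly deleting vertices of degree less than $D$ leaves a nonempty subgraph $F'$ of minimum degree at least $D$. Let $S$ be the set of variables that have a label in $V(F')$. Each of them touches at most $dT$ edges of $F'$, and so has at most $dT/D$ such labels. Choose one of these labels uniformly at random for each variable. Since $|F'|\ge D|S|/2$, the expected number of satisfied constraints is at least
\[
\frac{D|S|}{2}\Big(\frac{D}{dT}\Big)^2\ge\frac{d|S|}{N^{O(\delta^{1/4})}}.\qedhere
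\]
\end{proof}

While at least half of the constraints have both variables unassigned, apply Claim~\ref{claim:partial} to those constraints and fix the labels of $S$. When this stops, at least $|E|/(2d)$ variables have been assigned. So at least $|E|/N^{O(\delta^{1/4})}$ constraints are satisfied. \qed

\subsection{Proof of Theorem~\ref{thm:hard}(b)}
Let $X$ be an optimal set of $k$ vertices, spanning $m\ge1$ edges. We try all values of $m$. We repeatedly find a dense subgraph and remove its edges, until at least $m/2$ edges have been removed.

In one round, assign the vertices randomly to $4k$ classes, and give the remaining edges random colors from $[2m]$. Call a remaining edge inside $X$ \emph{good} if neither of its ends shares a class with another vertex of $X$, and no other such edge has its color. There are at least $m/2$ remaining edges inside $X$, and each is good with probability at least $1/4$. So with probability at least $1/8$ there are at least $m/16$ good edges, and they can serve as $F^*$ in Lemma~\ref{lem:oracle}. By keeping the best of $N$ independent trials, we find with high probability a subgraph with density at least $m/(64k\rho)$ and at most $2m\log^5N$ edges.

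At the end, the number of removed edges is at least $m/2$ and at most $3m\log^5N$. By the density bound, they have $O(k\rho\log^5N)$ endpoints. A random set of $k$ of these endpoints, or all of them if there are fewer, spans $\Omega(m/(\rho^2\log^{10}N))=m/N^{O(\sqrt\delta)}$ edges in expectation. \qed

\end{document}
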